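\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\newcommand{\p}{\partial}
\newcommand{\vphi}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bR}{\mathbf R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
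\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fe}{\mathfrak e}
\newcommand{\wh}{\widehat}

\title{The singular set of the Calabi flow\\ has codimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the Calabi flow at a finite time on a compact K\"ahler manifold of any complex dimension $n$, with no assumption on Sobolev constants or curvature. The points whose regularity scale is less than $r$ have volume $O(r^q)$ for every $q<4$, uniformly up to the final time. Consequently, the flow extends smoothly to that time on an open set of full volume, and every Gromov--Hausdorff limit is a smooth K\"ahler manifold outside a closed set of Minkowski dimension at most $2n-4$.
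\end{abstract}

\begingroup
\small
\tableofcontents
\endgroup

\section{Introduction}

The Calabi flow \cite{Calabi} is a fourth-order parabolic equation designed to move a K\"ahler metric towards an extremal metric in its class. In this paper, we estimate the size of the set on which it can first become singular.

Let $(M,J,\om)$ be a compact connected K\"ahler manifold of complex dimension $n$. If $\om_\vphi=\om+i\p\bar\p\vphi>0$, let $\mu_\vphi$ be the probability measure proportional to $\om_\vphi^n$, let $R_\vphi=\tr_{\om_\vphi}\Ric(\om_\vphi)$, and let $\underline R$ be the average of $R_\vphi$. Taking the initial metric as background, we write the flow as
\begin{equation}\label{eq:flow}
\p_t\vphi=R_\vphi-\underline R,\qquad \vphi(\cdot,0)=0.
\end{equation}
We denote the metric and the measure at time $t$ by $g(t)$ and $\mu_t$. The Calabi energy $\int_M(R-\underline R)^2\,d\mu_t$ is nonincreasing.

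Chen and He \cite{ChenHe1} proved short time existence. On Riemann surfaces, global existence goes back to Chru\'sciel \cite{Chrusciel}. Global weak solutions were constructed by Streets \cite{Streets} and studied by Berman, Darvas, and Lu \cite{BDL}. Much of the work on smooth solutions was guided by the following conjecture.

\begin{conjecture}[X.~X.~Chen]\label{conj}
The Calabi flow on a compact K\"ahler manifold develops no singularity in finite time.
\end{conjecture}

The flow can be continued as long as the Ricci curvature is bounded \cite{ChenHe1}, the scalar curvature is bounded \cite{ChenCheng}, or the scalar curvature is bounded in $L^p$ for some $p>n$ \cite{LZZ}. For $n=2$, Chen and He \cite{ChenHe2} analysed singularities under a uniform Sobolev bound, and Li, Wang, and Zheng \cite{LWZ} proved that this bound implies extension past any finite time. Chen, Li, Wang, and Zheng \cite{CLWZ} then removed the Sobolev hypothesis, which proves Conjecture~\ref{conj} for surfaces. The conjecture is false in high dimensions. OpenAI \cite{OpenAI} constructed a finite-time singularity on $\mathbb{CP}^{10}$, and examples of Kitamura on $\mathbb{CP}^7$ are reported in \cite[Section~1.1]{CLWZ}.

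An unconditional version of the extension theorem of \cite{LWZ} in all dimensions must therefore allow a singular set. Since the Calabi energy is scale invariant in real dimension four, one expects this set to have real codimension at least four. Such bounds are known for noncollapsed limits of Einstein metrics \cite{CCT,CN} and of Ricci flows \cite{Bamler2}. Their proofs rest on a Ricci bound or on Perelman's monotonicity formula, neither of which is available here.

We prove that the expected bound holds. Let $C_0,C_1,\dots$ be the dimensional constants in Proposition~\ref{prop:local}. The \emph{regularity scale} $\mathbf r(x,t)$ is the largest $r\le\min\{1,t^{1/4}\}$ such that
\[
|\nabla^k\Rm|\le C_kr^{-2-k}\quad\text{on }B_{g(t)}(x,r)\times[t-r^4,t]\quad\text{for all }k\ge0 .
\]

\begin{theorem}\label{thm:main}
Let $\vphi(t)$, $0\le t<T<\infty$, be a smooth Calabi flow on a compact K\"ahler manifold of any dimension. For every $q<4$ there is a constant $C$ such that
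\[
\mu_t\bigl\{x\in M:\mathbf r(x,t)<r\bigr\}\le Cr^q,\qquad T/2\le t<T,\quad 0<r\le1 .
\]
\end{theorem}

Letting $t\to T$, we obtain the following description of the flow at the final time.

\begin{corollary}\label{cor:main}
Let $\vphi(t)$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item The potentials converge uniformly to a H\"older continuous function $\vphi_T$. There is an open set $\Omega\subset M$ with $\mu_{\vphi_T}(\Omega)=1$ such that the flow extends to a smooth solution of \eqref{eq:flow} on $\Omega\times[0,T]$.
\item Every sequence $t_i\to T$ has a subsequence along which $(M,g(t_i))$ converges in the Gromov--Hausdorff sense to a compact metric space $Z$. There is a closed set $\Sigma\subset Z$ of upper Minkowski dimension at most $2n-4$ such that $Z\setminus\Sigma$ is a smooth K\"ahler manifold, on which the convergence is smooth.
\end{enumerate}
\end{corollary}

\begin{remark}
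These results concern $n\ge3$, where the extension theorems of \cite{LWZ,CLWZ} do not apply even under a Sobolev bound. For $n=2$ our argument gives only $\dim\Sigma\le0$, whereas $\Sigma$ is empty by \cite{CLWZ}. We do not decide Conjecture~\ref{conj} for $3\le n\le6$. The exponent four is the one determined by the scaling of the Calabi energy; we neither reach $q=4$ nor claim that some flow attains it.
\end{remark}

The proof of Theorem~\ref{thm:main} has four parts. We first bound the volume density in $L^{1+p}$, using a weighted volume of the kind employed for surfaces in \cite[Section~3.2]{CLWZ}. Secondly, in the spirit of Savin's small perturbation theorem \cite{Savin}, we show that the flow is regular in a holomorphic chart in which its potential is close to $|z|^2$. It remains to find such charts of radius about $r$ outside a set of volume about $r^4$. They cannot be taken linear in background coordinates, since the metric may be very far from $\om$.

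The third part is the main one. We freeze the flow and study the Nash entropy $\cE(x,t)$ of the heat kernel as a function of its base point, as Hein--Naber \cite{HN} and Bamler \cite{Bamler1} did for the Ricci flow. Up to errors controlled by the $L^2$ norm of the curvature, Bismut's formula \cite{Bismut} gives
\[
(\p_t-\Delta)\cE=\frac{\kappa}{2t},\qquad \p_t\cE\ge|\p\cE|^2,
\]
where $\kappa$ counts the directions in which the metric fails to split. The complex structure and the volume form force $\kappa$ to be almost at least four at nontrivial cone points. Integration then gives an ordinary differential inequality for the size of the set where $\cE$ is not small. This replaces the covering argument of quantitative stratification \cite{CNstrat}. In the last part, we turn the resulting splitting into a polynomial chart by means of peak sections, as in \cite{Tian,DS}, constructed here along Brownian paths.

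Section~\ref{sec:prelim} contains notation and two lemmas from pluripotential theory. The four parts above occupy Section~\ref{sec:estimates}, and they are combined in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $dd^c=i\p\bar\p$ and
\[
F=\log(\om_\vphi^n/\om^n),\qquad \tau=\tr_{\om_\vphi}\om,\qquad \Delta=g^{j\bar k}\p_j\p_{\bar k}=\tfrac12\Delta^{\mathbb R},\qquad |\p f|^2=\tfrac12|\nabla f|^2 .
\]
Norms and covariant derivatives refer to the evolving metric, and $\langle\cdot,\cdot\rangle$ is the real part of the Hermitian product. Let $\alpha$ be a K\"ahler form with bisectional curvature at most $K$, let $\sigma=\tr_{\om_\vphi}\alpha$, and let $\iota:(M,\om_\vphi)\to(M,\alpha)$ be the identity map. The Chern--Lu inequalities read
\begin{equation}\label{eq:CL}
\Delta\sigma\ge|\nabla\p\iota|^2+\langle\Ric,\alpha\rangle-K\sigma^2,\qquad \Delta\log\sigma\ge-|\Ric|-K\sigma .
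\end{equation}
On $\mathbb C^n$ we use the balls $B_r$ about the origin, the form $\om_E=dd^c|z|^2$, its Laplacian $\Delta_E$, and the measure $dz=\om_E^n$.

\subsection{The Calabi energy and the $L^2$ distance}

The $L^2$ norms of $\Rm$ and $R$ are related by Chern numbers \cite{Calabi}, and the Calabi energy is the squared speed of the flow for the $L^2$ distance $d_2$. Together with \cite[Theorem~3]{Darvas1}, its monotonicity gives
\begin{equation}\label{eq:basic}
\int_M|\Rm|^2d\mu_t\le C,\qquad \|\vphi(t)-\vphi(t')\|_{L^2(\mu_t)}\le Cd_2(\vphi(t),\vphi(t'))\le C|t-t'| .
\end{equation}
In particular, $\vphi(t)$ is bounded in $L^2(\mu_0)$, so $\sup_M\vphi(t)$ is bounded. We need a version of the second estimate with one exceptional set for all $t'$.

\begin{lemma}\label{lem:time}
Let $0<h\le t<T$ and $b>0$. There is a Borel set $E$ with $\mu_t(E)\le Ch^2b^{-2}$ such that, for each $t'\in[t-h,t]$, some bounded $\om$-plurisubharmonic function $v$ satisfies
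\begin{gather*}
v\le\min\{\vphi(t),\vphi(t')-b\},\qquad v\ge\vphi(t)-2b\ \text{ outside }E,\\
\mu_v\le\mu_t+\mu_{t'},\qquad \mu_v\le1_E\,\mu_t\ \text{ on }\{\vphi(t')>\vphi(t)+b\}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\psi=\vphi(t)$, let $\gamma_s$ be the $C^{1,\alpha}$ geodesic from $\psi$ to $\vphi(t')$ \cite{Chen}, and let $a_{t'}$ be its initial velocity. If $\gamma'_s$ is the geodesic to $\vphi(t'')$, nonpositive curvature \cite{CalabiChen,Darvas2} gives $d_2(\gamma_s,\gamma_s')\le Cs|t'-t''|$. Now $\gamma_s=\psi+sa_{t'}+o(s)$ uniformly, $d_2$ is dominated by the uniform distance, and $d_2(\psi+sc,\psi+sc')=s\|c-c'\|_{L^2(\mu_t)}+o(s)$ for smooth $c,c'$. Hence $\|a_{t'}-a_{t''}\|_{L^2(\mu_t)}\le C|t'-t''|$. Since $a_{t'}(x)$ is continuous in $t'$, summing over partitions shows that $a^*=\sup_{t'}|a_{t'}|$ has $L^2(\mu_t)$ norm at most $Ch$. Set $E=\{a^*\ge b\}$.

Let $v$ be the largest $\om$-plurisubharmonic function below $\min\{\psi,\vphi(t')-b\}$. By \cite{DR,Darvas2},
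\[
v=\inf_{0\le s\le1}(\gamma_s-bs),\qquad \mu_v\le1_{\{v=\psi\}}\mu_t+1_{\{v=\vphi(t')-b\}}\mu_{t'} .
\]
The first formula gives $\{v=\psi\}\subset E$ and, as $\gamma_s\ge\psi+sa_{t'}$, the lower bound for $v$. The second gives the remaining assertions.
\end{proof}

\subsection{Potentials close to the Euclidean one}

\begin{lemma}\label{lem:psh}
Let $\phi$ be plurisubharmonic on $B_r$, and set $w=\phi-|z|^2$.
\begin{enumerate}
\item Suppose $\|\phi\|_{C^a}\le\cM$ and $\|w\|_{L^1}\le x$, where $0<a<1$, $\cM\ge2$, and $x\ge1/\cM$. Then, for $r'<r$, we have $|w|\le C(x+x^{1/(n+1)})\log\cM$ on $B_{r'}$, where $C=C(n,a,r,r')$.
\item Suppose $\phi$ is smooth and $|w|\le\delta$. Put $\om_+=dd^c\phi$, $\om_-=\om_E$, and $\Theta=\om_+^k\wedge\om_-^{n-1-k}$. For every compactly supported Lipschitz function $U$,
\[
\int U^2\Bigl(\om_\pm+\frac{i\p w\wedge\bar\p w}{2\delta}\Bigr)\wedge\Theta\le e^2\int\bigl(U^2\om_\mp+2\delta\,i\p U\wedge\bar\p U\bigr)\wedge\Theta .
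\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The average $m(s)$ of $\phi$ over the ball of radius $s$ about $z$ is increasing and convex in $\log s$. For $s=c\min\{1,x^{1/(2n+2)}\}$, both $m(s)$ and $m(2s)$ equal $|z|^2+O(x+x^{1/(n+1)})$. This bounds $\phi(z)$ from above. Convexity bounds $m(s\cM^{-2/a})$ from below, and this number is within $1/\cM$ of $\phi(z)$.

(2) Integrate $U^2dd^ce^{\pm w/\delta}\wedge\Theta$ by parts and use the Cauchy--Schwarz inequality.
\end{proof}

\section{Estimates}\label{sec:estimates}

\subsection{A potential estimate}

\begin{proposition}\label{prop:potential}
Let $p_0=1/(2n+2)$. There is $a=a(n)\in(0,1)$ such that, for $t<T$ and $0<p\le p_0$,
\[
\|\vphi(t)\|_{C^a(M,\om)}+\int_M\bigl(e^{p_0F}+\tau^2\bigr)d\mu_t\le C,\qquad
\int_0^T\!\!\int_Me^{pF}\bigl(R^2+\tau^2+|\p F|^4\bigr)d\mu_t\,dt\le C(p).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: An integral inequality.}
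Let $0<p<1/(n+1)$, $u=pF-A\vphi$, and $B_{jk}=u_{jk}+u_ju_k$. Then $dd^cu=\alpha-\beta$, where
\[
\alpha=A\om+p\Ric(\om),\qquad \beta=A\om_\vphi+p\Ric .
\]
We take $A$ so large that $\alpha\ge\om$ and $\alpha$ has bisectional curvature at most $1/2$. Let $\sigma,b$ be the traces of $\alpha,\beta$. Write $[h]=\int he^ud\mu_t$, and $\chi(u)=\chi_{j\bar k}u_{\bar j}u_k$ in a unitary frame. If $\chi$ is closed, then $\tr\chi\cdot\Delta e^u-\langle\chi,dd^ce^u\rangle$ is a divergence, so
\begin{equation}\label{eq:closed}
\int\tr\chi\cdot\Delta e^u\,d\mu_t=[\langle\chi,\alpha-\beta\rangle+\chi(u)] .
\end{equation}
The Ricci identity gives
\begin{equation}\label{eq:bochner}
(e^uB_{jk}u_{\bar j})_{\bar k}-(e^u\Delta u\cdot u_{\bar j})_j=e^u\bigl(|B|^2+(\Ric+dd^cu)(u)-(\Delta u)^2\bigr).
\end{equation}
We integrate \eqref{eq:bochner}, use $[|\p u|^2]=[b-\sigma]$, and eliminate $\Ric(u)$ by \eqref{eq:closed}. This yields
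\begin{equation}\label{eq:Y}
(1-p)\int R\,\Delta e^ud\mu_t=\bigl[(1-p)\langle\Ric,\alpha-\beta\rangle+(\sigma-b)^2+A(b-\sigma)-|B|^2-\alpha(u)\bigr].
\end{equation}
Next, $X=\int\sigma\Delta e^ud\mu_t$ satisfies
\[
X=-[\langle\p\sigma,\p u\rangle]=[\sigma|\p u|^2+\sigma(\sigma-b)]=[\alpha(u)+\langle\alpha,\alpha-\beta\rangle]\ge[|\nabla\p\iota|^2+\langle\Ric,\alpha\rangle-\tfrac12\sigma^2]
\]
by \eqref{eq:closed} and \eqref{eq:CL}. We insert these four relations into
\[
0\le[|\iota_{jk}+u_j\iota_k+u_k\iota_j|^2]=[|\nabla\p\iota|^2+4\langle\p\sigma,\p u\rangle+2\sigma|\p u|^2+2\alpha(u)],
\]
keeping one copy of $\alpha(u)$. The terms containing $X$ cancel, and we find
\[
-[\alpha(u)]\le[-(1-p)\langle\Ric,\alpha\rangle-\tfrac32\sigma^2+2\sigma b+A\sigma].
\]
Thus the right side of \eqref{eq:Y} is at most $[b^2+Ab-(1-p)\langle\Ric,\beta\rangle-|B|^2-\frac12\sigma^2]$. Its part quadratic in the curvature is $p^2R^2-p(1-p)|\Ric|^2\le-p(1-(n+1)p)|\Ric|^2$. Therefore
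\begin{equation}\label{eq:weighted}
\frac d{dt}[1]=(1+p)\int R\,\Delta e^ud\mu_t-A[R-\underline R]\le C[1]-c\,[|\Ric|^2+|B|^2+\tau^2].
\end{equation}

\textbf{Step 2: Consequences.}
Since $\vphi$ is bounded above, \eqref{eq:weighted} bounds $e^F$ in $L^{1+p_0}(\mu_0)$. Ko\l odziej's theorem \cite{Kolodziej} then bounds $\vphi$ in $C^a$. For large $A$, the function $v=\log\tau-A\vphi$ satisfies $\Delta v\ge\tau-|\Ric|-C$ by \eqref{eq:CL}. As $\int e^v\Delta v\,d\mu_t\le0$, we obtain $\int\tau^2d\mu_t\le C$ from \eqref{eq:basic}.

Finally, for $p\le p_0$, apply \eqref{eq:weighted} to $\lambda u$ with $\lambda=\frac12,1,\frac32$. This bounds the space-time integrals of $e^{\lambda u}|u_{jk}+\lambda u_ju_k|^2$. Using the two larger values of $\lambda$ where $u\ge0$ and the two smaller ones elsewhere, we bound the integral of $e^u|\p u|^4$. Two choices of $A$ give the estimate for $\p F$.
\end{proof}

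The next lemma is contained in the work of Guo, Phong, Song, and Sturm \cite{GPSS} and Guedj and T\^o \cite{GT}. We recall the argument.

\begin{lemma}\label{lem:heat}
For each $\epsilon>0$, the heat kernels and the balls of the metrics $g(t)$, $t<T$, satisfy $p_s(x,y)\le C(\epsilon)s^{-n-\epsilon}$ and $\mu_t(B(x,r))\ge c(\epsilon)r^{2n+2\epsilon}$ for $s,r\le1$.
\end{lemma}

\begin{proof}
Let $U$ be a smooth domain of small measure $v$. Choose a smooth $\beta>0$ of mean one, bounded in $L^{1+\epsilon}(\mu_t)$ independently of $U$, with $\beta\ge v^{\epsilon-1}$ on $U$. By Yau's theorem, we solve $\mu_\psi=\beta\mu_t$. H\"older's inequality, Proposition~\ref{prop:potential}, and \cite{Kolodziej} bound the oscillation of $\psi$. Since $\Delta(\psi-\vphi)\ge n\beta^{1/n}-n$, the first Dirichlet eigenvalue of $U$ is at least $cv^{(\epsilon-1)/n}$. As $\epsilon$ is arbitrary, this Faber--Krahn inequality implies both assertions \cite{Grigoryan}.
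\end{proof}

\subsection{A local regularity estimate}

In this subsection, $\phi$ is a smooth solution of $\p_t\phi=R$ on $\overline{B_1}\times[-1,0]$, with $\om_\phi=dd^c\phi>0$. The background is Euclidean:
\[
g=(\phi_{j\bar k}),\quad F=\log\det g,\quad \tau=\tr g^{-1},\quad R=-\Delta F,\quad dV=e^Fdz,\quad w=\phi-|z|^2 .
\]
Given $N$ and $p$, we call $\phi$ \emph{$\ve$-flat} if $\sup_t\|w\|_{L^2(B_1)}\le\ve$ and
\[
\cM(\phi):=\sup_t\Bigl(\|\phi\|_{C^a(B_1)}+\int_{B_1}e^{p_0F}dV\Bigr)+\int_{-1}^0\!\int_{B_1}e^{pF}\bigl(1+R^2+\tau^2+|\p F|^4\bigr)dV\,dt\le\ve^{-N}.
\]

\begin{proposition}\label{prop:local}
For every $N$ there are $p\in(0,p_0]$ and $\ve_0>0$ with the following property. If $\phi$ is $\ve$-flat with $\ve\le\ve_0$, then on $B_{1/4}\times[-\frac14,0]$ we have $\frac12\om_E\le\om_\phi\le2\om_E$ and $|D^k\phi|+|\nabla^k\Rm|\le C_k$ for all $k$, where $C_k$ depends only on $n$ and $k$.
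\end{proposition}

We fix some notation for the proof. Let $\delta=\ve^{1/(n+2)}$ and $L=\ve^{-b}$, where $b=b(n)>0$ is small. Choose $m\ge8$ with $L^{-m}\le\ve^{N+2}$, and put $p=p_0/(m+1)$ and $f=e^{pF}$. We write $X\lesssim Y$ if $X\le L^cY$ for small $\ve$, with an absolute exponent $c$. Only finitely many such exponents occur, and $b$ is chosen afterwards. In particular, we may assume that $L^c\delta^{1/4}$ is small.

By Lemma~\ref{lem:psh}(1), $|w|\le\delta$ on $B_{3/4}$. Let $\Xi=\sum_{k=0}^{n-1}\om_\phi^k\wedge\om_E^{n-1-k}$. By the Chern--Levine--Nirenberg inequalities, $\om_E\wedge\Xi$ and $i\p w\wedge\bar\p w\wedge\Xi$ have bounded mass on $B_{1/2}$. Let $\eta$ be the $m$th power of a cutoff function supported in $B_{1/2}$ and equal to one on $B_{1/3}$. Then
\begin{equation}\label{eq:eta}
|D^j\eta|^2\le CL^{2j}\eta(\eta+L^{-m}),\qquad j\le4 .
\end{equation}
With $u=pF$ and $B_{jk}=u_{jk}+u_ju_k$, we define at each time
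\begin{align*}
\cD&=\int\eta f\bigl(|\Ric|^2+|B|^2\bigr)dV,&\cR&=\ve^2+L^{-m}\int_{B_1}f\bigl(1+R^2+\tau^2+|\p F|^4\bigr)dV,\\
\cH&=\int\eta(e^{F/2}-1)^2dz,&\cP&=\int\eta f|\p F|^2\bigl(1+\tau+|\p w|^2\bigr)dV,\\
\cI(U)&=\int\eta\,i\p U\wedge\bar\p U\wedge\Xi,&\cV&=\int\eta f\bigl(|g^{-1}-I|^2+(1+\tau)|\p w|^2+(1+\tau^2)w^2\bigr)dV.
\end{align*}
Note that $\int\cR\,dt\le2\ve^2$. The function $H=fe^F-1-(1+p)(e^F-1)$ satisfies
\begin{equation}\label{eq:H}
(e^{F/2}-1)^2+(f-1)^2f^{-1}e^F\le CH,\qquad \int\eta H\,dz\lesssim\cH+\ve^2 .
\end{equation}
For the second inequality, use $H\le CL(e^{F/2}-1)^2$ where $f\le L$, and $\int_{\{f>L\}}f\,dV\le L^{-m}\ve^{-N}$.

\begin{lemma}\label{lem:interp}
At each time, $\cH+\cP+\cV\lesssim\cR+\cR^{1/4}\cD^{3/4}+\delta^{1/2}\cD$.
\end{lemma}

\begin{proof}
Put $\cD'=\cD+\cH+\cR$, $\cR'=\cR+\delta^2\cD'$, $\cH'=\cH+\cR'$, and $\cS=(\cH'\cD')^{1/2}$.

\textbf{Step 1: Two Hardy inequalities.}
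We apply Lemma~\ref{lem:psh}(2) to $\sqrt\eta\,U$ and use \eqref{eq:eta}. The lower sign with $k=n-1$ gives a dimensional constant $C_*\ge n$ such that
\begin{equation}\label{eq:hardy1}
\int\eta U^2(\tau+|\p w|^2)dV\le C_*\int\eta(U^2+\delta|\p U|^2)dV+L^{-m}\int_{B_1}U^2\tau\,dV .
\end{equation}
For $|U|\le1$, the upper sign and induction on $k$ give
\begin{equation}\label{eq:hardy2}
\int\eta U^2\om_E\wedge\Xi\le C\int\eta U^2dz+C\delta\,\cI(U)+C\ve^2 .
\end{equation}

\textbf{Step 2: The Monge--Amp\`ere operator.}
Since $(e^F-1)dz=dd^cw\wedge\Xi$, we have
\[
\cI(w)=-\int\eta w(e^F-1)dz+\frac12\int w^2dd^c\eta\wedge\Xi .
\]
By \eqref{eq:hardy2} with $U=w$, it follows that
\begin{equation}\label{eq:I}
\cI(w)\lesssim\ve^2+\ve\cH^{1/2}+\delta\cH\lesssim(\cH'\cR')^{1/2}.
\end{equation}
The form $(e^F-1-\Delta_Ew)dz$ is the product of $(dd^cw)^2=-dd^c(i\p w\wedge\bar\p w)$ with a positive combination of the forms $\om_\phi^k\wedge\om_E^{n-2-k}$. Hence, for compactly supported $\zeta$,
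\begin{equation}\label{eq:MA}
\Bigl|\int\zeta(e^F-1-\Delta_Ew)dz\Bigr|\le C\int|D^2\zeta|\,i\p w\wedge\bar\p w\wedge\Xi .
\end{equation}
Pointwise, we have
\[
c\min\{|g-I|^2,1\}\le(\tr g-ne^{F/n})+(e^{F/2}-1)^2\le\Delta_Ew-(e^F-1)+C(e^{F/2}-1)^2 .
\]
Taking $\zeta=\eta$ in \eqref{eq:MA}, we conclude that
\begin{equation}\label{eq:aniso}
\int\eta\min\{|g-I|^2,1\}\,dz\lesssim\cH+\ve^2 .
\end{equation}

\textbf{Step 3: Gradients.}
The function $U=\sqrt f\,|\p F|$ satisfies $|\p U|^2\le Cf(|B|^2+|\Ric|^2)$. Thus \eqref{eq:hardy1} gives $\cP\le C\int\eta f|\p F|^2dV+C\delta\cD+C\cR$. By \eqref{eq:H},
\[
p\int\eta f|\p F|^2dV=\int(f-1)\bigl(\eta R-\langle\p\eta,\p F\rangle\bigr)dV\lesssim(\cH+\ve^2)^{1/2}(\cD+\cP+\cR)^{1/2}.
\]
Hence $\cP\lesssim\cS$. Now set $\chi=(\sqrt\tau-\sqrt{2C_*})_+$ and
\[
\cT=\int\eta f\chi^2(\tau+|\p w|^2)dV,\qquad \cU=\int\eta f|\p\chi|^2dV .
\]
By \eqref{eq:CL}, $\Delta\sqrt\tau\ge-\frac12|\Ric|\sqrt\tau$. Testing with $\eta f\chi$ gives $\cU\lesssim(\cD\cT)^{1/2}+\cT+\cP+\cR$. On the other hand, \eqref{eq:hardy1} with $U=\sqrt f\chi$ gives $\cT\le C\delta(\cU+\cP)+C\cR$. Therefore
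\[
\cT\lesssim\delta\cS+\cR,\qquad \cU\lesssim\cS .
\]

\textbf{Step 4: The volume density.}
Let $G=\max\{-1,\min\{F,1-\chi\}\}$. Its gradient vanishes almost everywhere outside $\{F>-1,\ \chi<2\}$. On this set $f\ge c$ and $\om_E\le C\om_\phi$, so $\cI(G)\le C(\cP+\cU)\lesssim\cS$. Moreover, $G$ differs from $\max\{-1,\min\{F,1\}\}$ by at most $\chi1_{\{F>-1\}}$. Consequently,
\[
\int\eta G^2dz\le C(\cH+\cT),\qquad \cH\le C\int\eta G\,dd^cw\wedge\Xi+C\cT .
\]
Integrating by parts and using \eqref{eq:hardy2} for $G$, we obtain $\cH\lesssim(\cI(w)\cS)^{1/2}+\cT$. By \eqref{eq:I}, this gives $\cH'\lesssim\cH'^{1/2}(\cR'\cD')^{1/4}$, and so $\cH'\lesssim(\cR\cD')^{1/2}+\delta\cD'$. It follows that $\cD'\lesssim\cD+\cR$, and that $\cS$ satisfies the asserted bound.

\textbf{Step 5: The remaining terms.}
It suffices to prove $\cV\lesssim\cS$. The set $\{\chi\ge1\}$ contributes at most $C\cT$. On its complement $\tau\le C$. There the terms containing $|g^{-1}-I|^2$ and $w^2$ are controlled by \eqref{eq:H} and \eqref{eq:aniso}, since $fe^F\le C(1+H)$. Finally, testing $\Delta w=n-\tau$ with $\eta fw$ gives
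\[
\int\eta f|\p w|^2dV\lesssim\int\eta f\bigl((1+\tau)w^2+(\tau-n)^2+|\p F|^2\bigr)dV+\cR\lesssim\cS .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:linear}
For $-\frac12\le t\le0$ and $\zeta\in C_c^\infty(B_{1/3})$, we have $\|Dw(t)\|_{L^2(B_{1/3})}\lesssim\ve$ and
\[
\Bigl|\int\zeta\,(w(0)-w(t))\,dz+\int_t^0\!\!\int w\,\Delta_E^2\zeta\,dz\,ds\Bigr|\lesssim\ve^2\|\zeta\|_{C^4}.
\]
\end{lemma}

\begin{proof}
Here $dd^cu=-p\Ric$. The pointwise identities behind \eqref{eq:closed} and \eqref{eq:bochner} therefore give
\begin{equation}\label{eq:div}
(1-p)R\,\Delta f=-f\bigl(|B|^2+p(1-p)|\Ric|^2-p^2R^2\bigr)+\operatorname{div}Z,
\end{equation}
where $|Z|\le Cf|\p F|(|B|+|\Ric|)$. For $\Theta=\Theta(z,w)$ compactly supported in $z$, the flow equation gives
\begin{equation}\label{eq:chain}
\frac d{dt}\int\Theta f\,dV=\int R\bigl(\Theta_wf+(1+p)\Delta(\Theta f)\bigr)dV .
\end{equation}
Let $q=\Delta_E\eta/(\eta+L^{-m})$, so that $\|q\|_{C^2}\lesssim1$ and $\Delta_E\eta=\eta q+L^{-m}q$. We take
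\[
\Theta=\eta\bigl(1-(1+p)qw\bigr)\ge\eta/2,\qquad Y=\int\Theta f\,dV-\int\eta\,dz .
\]
The term containing $q$ cancels the linear part of $Y$. Indeed, \eqref{eq:H}, \eqref{eq:I}, and \eqref{eq:MA} give $|Y-\int\eta H\,dz|\lesssim\ve^2+\ve\cH^{1/2}+\delta\cH$. Thus $\cH\lesssim Y_++\ve^2$ and $|Y|\lesssim\cH+\ve^2$. Also,
\[
\Delta\Theta+(1+p)^{-1}\Theta_w=(\Delta-\Delta_E)\eta+L^{-m}q-(1+p)\Delta(\eta qw).
\]
By \eqref{eq:div}, \eqref{eq:chain}, and \eqref{eq:eta}, we find $Y'+2c\cD\lesssim(\cD+\cR)^{1/2}(\cP+\cV+\cR)^{1/2}$. Lemma~\ref{lem:interp} and Young's inequality now give
\[
Y'+L^2|Y|+c\cD\lesssim\cR .
\]
We multiply by $\xi=(1+t)^{m+1}$ and integrate, using $\xi'\le L^2\xi+CL^{-m}$ and $L^{-m}|Y|\le C\ve^2$. Together with \eqref{eq:I} and Lemma~\ref{lem:interp}, this proves
\begin{equation}\label{eq:cacc}
\sup_{t\ge-1/2}\bigl(\cH+\cI(w)\bigr)+\int_{-1/2}^0(\cD+\cP+\cV)\,dt\lesssim\ve^2 ,
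\end{equation}
and in particular the bound for $Dw$.

Now let $\|\zeta\|_{C^4}\le1$ and take $\Theta=\zeta w$ in \eqref{eq:chain}. We have $|\int\zeta w(fe^F-1)dz|\lesssim\ve^2$, and \eqref{eq:div} gives $|\int R\,\Delta(\zeta wf)dV|\le C(\cD+\cP+\cV)$. The remaining term is
\[
\int\zeta Rf\,dV=p\int\zeta f|\p F|^2dV-\frac1p\int(f-1)(\Delta-\Delta_E)\zeta\,dV-\int\Bigl(e^F-1+\frac Hp\Bigr)\Delta_E\zeta\,dz .
\]
The lemma follows from \eqref{eq:H}, \eqref{eq:MA}, and \eqref{eq:cacc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
We use the preceding lemmas with $N$ replaced by $\max\{N+1,4n+9\}$. After this change, the parabolic rescaling of $\phi$ by a factor two about any point of $B_{1/2}\times[-\frac12,0]$ is $C\ve$-flat, up to an affine function.

\textbf{Step 1: Improvement of flatness.}
Let $h=\ve^{1/(2n+8)}$ and $\theta=h^{1/(n+3)}$, and let $w_h$ be the spatial mollification of $w$ at scale $h$. By Lemma~\ref{lem:linear}, $\|w-w_h\|_{L^2(B_{1/4})}\lesssim\ve h$ for $t\ge-\frac12$. Moreover,
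\[
e(t)=w_h(t)-w_h(0)+\int_0^t\Delta_E^2w_h\,ds
\]
satisfies $|D^je|\lesssim\ve h^{4-j}$ on $B_{1/4}$ for $j\le4$. We apply interior $L^q$ estimates \cite{Solonnikov} to $(\p_t+\Delta_E^2)(w_h-e)=-\Delta_E^2e$. They give a quadratic polynomial $P(z)$, with coefficients $\lesssim\ve$, such that
\begin{equation}\label{eq:decay}
\sup_{t\ge-s^4}\|w-P\|_{L^2(B_{2s})}\lesssim\ve s^{n+3},\qquad \theta\le s\le\tfrac1{16}.
\end{equation}
Write $|z|^2+P=|S^{-1}z|^2+l$, where $l$ is pluriharmonic and $S$ is complex linear with $|S-I|\lesssim\ve$. The solution $\phi'(z,t)=\theta^{-2}(\phi-l)(\theta Sz,\theta^4t)$ has $\cM(\phi')\le C\theta^{-2n-4}\ve^{-N}$. If $b$ is small, it is therefore $\ve\theta^{1/2}$-flat.

\textbf{Step 2: Iteration.}
Repeating Step 1, we obtain $\ve_j$-flat rescalings at the radii $r_j=(\ve_j/\ve)^2$. The products of the matrices $S$ stay near $I$. For $r_{j+1}\le r\le r_j$, \eqref{eq:decay} shows that the scale invariant $L^\infty_tL^2_z$ distance from $w$ to quadratic polynomials, at radius $r$, is at most $C\ve_j^{1/2}\le C\ve^{1/4}r^{1/8}$. This holds about every point of $B_{1/2}\times[-\frac12,0]$. By Campanato's theorem, the parabolic $C^{2+1/8}$ norm of $w$ on this cylinder is at most $C\ve^{1/4}$.

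\textbf{Step 3: Higher derivatives.}
The equation has the form $\p_t\phi+g^{i\bar j}g^{k\bar l}\phi_{i\bar jk\bar l}=O(|D^3\phi|^2)$. Maximise the product of $|D^3\phi|$ and the parabolic distance to the parabolic boundary of the cylinder. If the maximum is large, rescale there by $r=|D^3\phi|^{-1}$ and subtract the quadratic Taylor polynomial. On the unit cylinder, the result is $O(r^{1/8})$, and its third derivative has norm at most two, and one at the origin. The $L^q$ estimates bound this derivative in a H\"older norm, a contradiction for small $r$. Thus $D^3\phi$ is locally bounded, and the $L^q$ and Schauder estimates complete the proof.
\end{proof}

\subsection{Estimates along Brownian paths}

For the rest of Section~\ref{sec:estimates}, we fix one metric $g$ of the flow, and $t$ denotes time for the heat semigroup $P_t=e^{t\Delta}$. The constants are uniform along the flow. We often work in units where $t=1$, that is, with the metric $g/t$. The number $\ell=1+|\log t|$ always refers to the original units.

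Let $X_s$ be Brownian motion from $x$, and let $W_s$ be its antidevelopment, a standard Brownian motion in $T_xM$; see \cite{Hsu}. For a time-dependent section $u_s$ of a bundle, $\wh u_s$ denotes $u_s(X_s)$ transported back to $x$ along the path. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable.

Let $\bR$ be the tensor formed by $\Rm$ and a fixed basis of the $\om$-harmonic two-forms containing $\om$. Thus $|\bR|$ is comparable to $|\Rm|+\tau$. We measure all errors by
\[
\cK(x,t)=t\,\E\Bigl(\int_0^t|\bR|^2(X_s)\,ds+\sup_{s\le t}|B_s|^2\Bigr),\qquad B_s=\int_0^s\wh{\nabla\bR}\,ds',\qquad \fe=\ell\cK^{1/2}+\ell^2\cK .
\]
The function $\cK$ is scale invariant and increasing in $t$. By the Markov property, $\cK(X_s,t-s)$ is bounded by a nonnegative martingale of mean $4\cK(x,t)$. Moreover,
\begin{equation}\label{eq:K}
\int_M\cK(x,t)\,d\mu_\vphi(x)\le Ct^2 .
\end{equation}
Indeed, start the horizontal Brownian motion on the unitary frame bundle from its reversible measure. Then $B$, the covariation of $\wh\bR$ and $W$, is the difference of the backward and forward It\^o integrals of $\wh\bR$, as in \cite{LZ}. Doob's inequality gives $\E\sup|B|^2\le Ct\int|\bR|^2d\mu_\vphi$.

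Writing $p=p_t(x,\cdot)$, we define the scale invariant quantities
\[
\cE(x,t)=n\log(2\pi et)+\E\log p(X_t),\qquad \kappa(x,t)=t^{-1}\,\E\bigl|W_t-\E(W_t\mid X_t)\bigr|^2 .
\]
Both vanish on $\mathbb C^n$, and $\cE(\cdot,t)\to0$ uniformly on $M$ as $t\to0$. By Lemma~\ref{lem:heat} and the finiteness of the volume,
\begin{equation}\label{eq:crude}
\|\log p(X_t)\|_4\le C\ell,\qquad \cE\le\epsilon'\ell+C(\epsilon')\quad\text{for every }\epsilon'>0 .
\end{equation}

\begin{lemma}\label{lem:entropy}
For $t\le1$,
\begin{equation}\label{eq:harnack}
2t(\p_t-\Delta)\cE=\kappa+O(\fe),\qquad t|\p\cE|^2\le t\p_t\cE+C\fe .
\end{equation}
In units where $t=1$, the following also hold.
\begin{enumerate}
\item For every function $f$ and $0<\theta<1$,
\[
\cE(x,1)-\cE(x,\theta)\le C\theta^{-2}\bigl(\|f(X_1)-\tfrac12|W_1|^2\|_2^2+\cK^{1/2}\|f(X_1)\|_4\bigr).
\]
\item Suppose $\p_t\cE\le\delta$ and $\fe\le\delta\le1$. Put $Z_s=-\nabla P_{1-s}\log p$. Then $\E|\wh Z_1-W_1|^2\le C\delta$. There is a number $c_0>0$ such that, with probability at least $1-C\delta^{1/4}$,
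\[
\sup_{s\le1}|\wh Z_s-W_s|\le\delta^{1/4},\qquad \bigl|\log(p(X_1)/c_0)+\tfrac12|W_1|^2\bigr|\le\delta^{1/8}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $t=1$. For smooth $f$, let $u_s=P_{1-s}f$ and $M_s=\wh{\nabla u_s}$. By It\^o's formula,
\[
f(X_1)=u_0(x)+\int_0^1M\,dW,\qquad dM=\wh{\nabla^2u}\,dW+O(|\bR||M|)\,ds .
\]
We estimate the drift by the Cauchy--Schwarz and Burkholder inequalities, obtaining
\begin{align}
\nabla P_1f(x)&=\E M_1+O(\cK^{1/2}\|f(X_1)\|_2)=\E\bigl(f(X_1)W_1\bigr)+O(\cK^{1/2}\|f(X_1)\|_2),\label{eq:bismut}\\
\E\langle M_1,W_1\rangle&=\E\,\Delta^{\mathbb R}f(X_1)+O(\cK^{1/2}\|f(X_1)\|_4).\notag
\end{align}
Differentiating the definition of $\cE$ gives
\[
2\p_t\cE=2n-\E|\nabla_y\log p|^2,\qquad 2(\p_t-\Delta_x)\cE=2n-\E|\nabla_x\log p|^2 .
\]
By duality, \eqref{eq:bismut} says that $\|\nabla_x\log p-\E(W_1\mid X_1)\|_2\le C\cK^{1/2}$. This proves the equation in \eqref{eq:harnack}. Since $\E\,\Delta^{\mathbb R}f=-\E\langle\nabla f,\nabla\log p\rangle$, we also have
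\begin{equation}\label{eq:square}
\E|M_1-W_1|^2=\E|\nabla(f+\log p)|^2+2\p_t\cE+O(\cK^{1/2}\|f(X_1)\|_4).
\end{equation}
Now take $f=-\log p$. Then $\E|M_1-W_1|^2=2\p_t\cE+O(\fe)\le2n+O(\fe)$, while \eqref{eq:bismut} gives $\nabla\cE=-\E(M_1-W_1)+O(\ell\cK^{1/2})$. The inequality in \eqref{eq:harnack} follows from Jensen's inequality.

For this $f$, the process $M-W$ is a martingale up to a drift of expected variation $O(\fe)$. Thus (2) follows from Doob's inequality and the identity
\[
f(X_1)-\tfrac12|W_1|^2=\text{const}+\int_0^1(M-W)\,dW .
\]
This identity holds for every $f$. To prove (1), combine it with \eqref{eq:square} at time $s$, applied to $u_s$, which gives $2s^2\p_s\cE\le\E|M_s-W_s|^2+C\cK^{1/2}\|f(X_1)\|_4$.
\end{proof}

We next prove a Taylor formula. For each $A\ge0$, the class $A[\om]/2\pi$ is at bounded distance from an integral class. Hence there is a Hermitian line bundle $L_A$ with a unitary connection of curvature $-i(A\om_\vphi+\beta_A)$, where $\beta_A$ is $\om$-harmonic and bounded independently of $A$. We take $L_0$ trivial. In units where $t=1$, the parameter $A$ is replaced by $At$. Its model is the line bundle over $T_xM$ with constant curvature $-iA\om_\vphi(x)$. In the radial gauge, the development of a section $v$ of the model is $e^{iA\mathsf a_s}v(W_s)$, where $\mathsf a$ is the L\'evy area of $W$.

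\begin{lemma}\label{lem:taylor}
In units where $t=1$, suppose $A\le1$ and $\cK=\cK(x,1)\le1$. Let $\sigma$ be a Borel section of $L_A$ with $|\sigma|\le1$, and let $u_s=P_{1-s}\sigma$ be defined using the connection Laplacian.
\begin{enumerate}
\item We have $|\nabla u_0(x)|\le C$, and $\E|\wh{\nabla u_s}-\nabla u_0(x)|^2\le C(s+\cK)$ for $s\le\frac14$.
\item For each $d\ge1$ there are polynomials $Q_s$ of degree at most $d$, with coefficients bounded and Lipschitz in $s$, such that $Q_0(0)=u_0(x)$, $DQ_0(0)=\nabla u_0(x)$, and
\[
\bigl\|\wh u_s-e^{iA\mathsf a_s-A|W_s|^2/4}Q_s(W_s)\bigr\|_2\le C\bigl(s^{(d+1)/2}+\cK^{1/4}\bigr).
\]
The bounds in (2) depend on $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Approximate derivatives.}
Let $\Omega^0=-iA\om_\vphi$. On $(T^*M)^{\otimes k}\otimes L_A$, define parallel endomorphisms by $\mathsf A_0=0$ and $(\mathsf A_{k+1}T)_a=\Omega^0_{ba}T_b+\mathsf A_kT_a$, in a real orthonormal frame. Suppose that $u^k$ is a bounded solution of $(\p_s+\frac12\Delta^{\mathbb R})u^k=\mathsf A_ku^k$ on $[0,2^{-k}]$, starting with $u^0=u$. Put $N^k=\wh{u^k}$ and $M^k=\wh{\nabla u^k}$. The commutation formula gives
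\begin{align*}
dN^k&=M^kdW+\mathsf A_kN^kds,\\
dM^k&=\wh{\nabla^2u^k}\,dW+\bigl(\mathsf A_{k+1}M^k+\wh\bR*M^k\bigr)ds+dB*N^k .
\end{align*}
The first equation gives $\E\int|M^k|^2ds\le C$. In the second we integrate the last term by parts, and find $\E M^k_s=e^{s\mathsf A_{k+1}}M^k_0+O(\cK^{1/2})$. Hence $|M^k_0|\le C(1+\cK^{1/2})$; the assumption $\cK\le1$ has not been used. By the Markov property, the same statements hold conditionally at each time $s\le2^{-k-1}$, with $\cK(X_s,1-s)$ in place of $\cK$.

We truncate $\nabla u^k$ at time $2^{-k-1}$ at a large constant level, and use this as the terminal value of $u^{k+1}$. The conditional statements give
\begin{equation}\label{eq:approx}
\sup_s\E|M^k_s-N^{k+1}_s|^2\le C\cK,\qquad \E\sup_s|M^k_s-N^{k+1}_s|\le C\cK^{1/2},\qquad \sup_s\E|M_s^k|^2\le C,
\end{equation}
where $s\le2^{-k-1}$. The cases $k=0,1$ prove (1).

\textbf{Step 2: Commutation relations.}
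The process $M^k-N^{k+1}-B*N^k$ has expected supremum $O(\cK^{1/2})$, and its drift has expected variation $O(\cK^{1/2})$. By Davis's inequality, $\E\int|\wh{\nabla^2u^k}-M^{k+1}|\,ds\le C\cK^{1/2}$. The Ricci identity and \eqref{eq:approx} show that the bounded process
\[
N^{k+2}_{ab}-N^{k+2}_{ba}-\Omega^0_{ab}N^k
\]
is $O(\cK^{1/4})$ in $L^2(ds\,d\PP)$. After multiplication by $e^{-s\mathsf A_{k+2}}$ it is a martingale. Thus its initial value is $O(\cK^{1/4})$, and so is the $L^2$ norm of its stochastic integrand on half the interval. Using \eqref{eq:approx} and repeating this argument, we see that the tensors $N^k_0$ satisfy the Ricci identities of the model bundle, in every pair of adjacent indices, up to $O(\cK^{1/4})$.

\textbf{Step 3: Comparison with the model.}
The connection Laplacian of the model preserves the finite-dimensional space of sections $e^{-A|y|^2/4}Q(y)$ with $\deg Q\le d$. Let $v_s$ solve $(\p_s+\frac12\Delta^{\mathbb R})v=0$ in this space, with the symmetric part of $\nabla^kv_0(0)$ equal to that of $N^k_0$ for $k\le d$. By Step 2, $\nabla^kv_0(0)=N_0^k+O(\cK^{1/4})$. Let $D_k$ be the supremum over $[0,s]$ of $\|N^k-\wh{\nabla^kv}\|_2$. For small $s$, It\^o's formula and \eqref{eq:approx} give $D_k\le C\cK^{1/4}+C\sqrt s\,D_{k+1}$ for $k\le d$. Since $D_{d+1}\le C$, this proves (2).
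\end{proof}

\subsection{The entropy estimate}

Fix $0<\epsilon<1/10$. For small $t$, put $t_1=t^{1-\epsilon}$, and let $G_t$ be the set of points $x$ such that
\begin{equation}\label{eq:good}
\begin{gathered}
\cK(x,s)\le s^\epsilon\ \text{ for }s\le t_1,\qquad \int_0^tP_{t-s}\fe(\cdot,s)(x)\,\frac{ds}s\le t^{\epsilon/2},\\
\E(|F(X_{t_1})|-C\ell)_+^2\le t,\qquad \PP\bigl(\sup\nolimits_{s\le t}\tau(X_s)>t^{-6}\bigr)\le t .
\end{gathered}
\end{equation}
By Chebyshev's inequality,
\begin{equation}\label{eq:Gt}
\mu_\vphi(M\setminus G_t)\le Ct^{2-3\epsilon}.
\end{equation}
For the first condition, use \eqref{eq:K} at dyadic times. For the second, use \eqref{eq:K} and $\fe\le s^\epsilon+2s^{-\epsilon}(1+|\log s|)^2\cK$. For the third, with $C$ large, use $\int e^{p_0|F|}d\mu_\vphi\le C$. For the last, note that $(\Delta\sqrt\tau)_-$ is bounded in $L^1(\mu_\vphi)$ by \eqref{eq:CL}, and apply Doob's inequality to the stationary process.

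The volume density is almost constant along paths from $x\in G_t$. More precisely,
\begin{equation}\label{eq:F}
|F(x)|\le C\ell,\qquad \E\sup_{s\le t}|F(X_s)-F(x)|^2+\E\int_0^t\bigl(|\nabla F|^2+|\nabla\vphi|^2+\tau\bigr)ds\le t^{\epsilon/3}.
\end{equation}
To see this, let $f$ be the truncation of $F$ at level $C\ell$, and let $u_s=P_{t_1-s}f$. Since $|\Delta F|+\tau\le C|\bR|$, It\^o's formula gives
\[
|F(x)-u_0(x)|^2+\E\int_0^{t_1}|\nabla F-\nabla u_s|^2ds\le C(\cK(x,t_1)+t).
\]
Lemma~\ref{lem:taylor}(1) at scale $t_1$ gives $\E\int_0^t|\nabla u_s|^2ds\le C\ell^2t/t_1$. The same argument applies to $\vphi$, and \eqref{eq:F} follows.

We call $x$ \emph{split at scale $t$} if, in units where $t=1$, there is $f:M\to T_xM$ with $|f|\le2C(n)$ and $\nabla P_1f(x)=\mathrm{Id}$. The constant $C(n)$ is fixed in the next proof.

\begin{lemma}\label{lem:split}
Let $t$ be small.
\begin{enumerate}
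\item If $\cK(x,t)$ is small and $\kappa(x,t)\le\frac12$, then $x$ is split at scale $t$. If $\cK(x,t)\le1$ and $x$ is split at scale $t$, then $\kappa(x,s)\le C(s/t+\cK(x,t))$ for $s\le t$.
\item For each $\eta\in(0,1)$ there is $\delta>0$ such that, if $t\le\delta$, $x\in G_t$, $t\p_t\cE(x,t)\le\delta$, and $\kappa(x,t)\le4-2\eta$, then $\cE(x,t)\le\eta$.
\item If $\eta>0$ is small enough, $t$ is small depending on $\eta$, $x\in G_t$, and $\cE(x,t)\le2\eta$, then $x$ is split at scale $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use units where $t=1$ and write $\zeta(X_1)=\E(W_1\mid X_1)$. The symmetric matrix $\Gamma=\E(\zeta(X_1)\otimes W_1)$ satisfies $0\le\Gamma\le I$ and $\tr\Gamma=2n-\kappa$. Since $\|\zeta(X_1)\|_4\le\|W_1\|_4$, truncating $\zeta$ at a high level changes this matrix only slightly. By \eqref{eq:bismut}, the truncation $f$ has $\nabla P_1f(x)$ close to $\Gamma$.

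\textbf{Step 1: Proof of (1).}
If $\kappa\le\frac12$, then $\Gamma\ge I/2$. A linear change of $f$ gives $\nabla P_1f(x)=\mathrm{Id}$ and $|f|\le C(n)$. For a splitting map $f$, Lemma~\ref{lem:taylor}(1) gives $\E|u_s(X_s)-u_0(x)-W_s|^2\le Cs(s+\cK)$. This proves (1).

We record a consequence, in the original units. Suppose $x\in G_t$ and $\kappa(x,t')\le\frac12$ for some $t'\le t$. Applying (1) from $t'$ to $\sqrt{st'}$, and then from $\sqrt{st'}$ to $s$, we obtain $\kappa(x,s)\le C((s/t')^{1/2}+s^{\epsilon/2})$. Lemma~\ref{lem:entropy}(1) at scale $s$, with $f=|\zeta|^2/2$, gives
\begin{equation}\label{eq:increment}
\cE(x,s)-\cE(x,s/2)\le C\bigl(\kappa(x,s)+\cK(x,s)\bigr)^{1/2}.
\end{equation}
Summing over dyadic scales, we find
\begin{equation}\label{eq:smallE}
\cE(x,s)\le C\bigl((s/t')^{1/4}+s^{\epsilon/4}\bigr),\qquad s\le t' .
\end{equation}

\textbf{Step 2: Proof of (2).}
At least $2n-3$ eigenvalues of $\Gamma$ are $\eta/2$ or larger. The complex span of a real subspace of dimension $2n-3$ has dimension at least $n-1$. By compactness of the Grassmannian, there are therefore real functions $f^1,\dots,f^{n-1}$, bounded in terms of $\eta$, such that $u^j_s=P_{1-s}f^j$ satisfy $|\p u_0^1\wedge\dots\wedge\p u_0^{n-1}|(x)\ge1$.

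By Lemma~\ref{lem:taylor}(1), $\wh{\p u^j_\theta}$ is close in probability to $\p u_0^j(x)$ if $\theta$ and $\delta$ are small, depending on $\eta$. In background coordinates near $x$, let $\Upsilon$ be the form $dz^1\wedge\dots\wedge dz^n$ divided by its norm. Its connection form is a multiple of $d^c\log\det g$, which is coclosed. Thus \eqref{eq:F} shows that $\wh\Upsilon_\theta$ is close in probability to $\Upsilon(x)$.

The forms $\p u^j_\theta$ and $\Upsilon$ determine a unitary coframe at $X_\theta$, by the Gram--Schmidt process. Hence parallel transport from $X_\theta$ to $x$ is close in probability to a function of $X_\theta$ alone. We now fix $\theta$ and decrease $\delta$. By Lemma~\ref{lem:entropy}(2), $W_\theta$ is close to the transport of $Z_\theta(X_\theta)$. After truncation, we conclude that $\kappa(x,\theta)\le\frac12$. By \eqref{eq:smallE}, there is $\theta'=\theta'(\eta)$ such that $\cE(x,\theta')\le\eta/2$ for small $\delta$.

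Finally, Lemma~\ref{lem:entropy}(2) shows that a truncation of $-\log(p(X_1)/c_0)$ tends to $|W_1|^2/2$ in $L^4$ as $\delta\to0$. Lemma~\ref{lem:entropy}(1) gives $\cE(x,1)-\cE(x,\theta')\le\eta/2$ for small $\delta$.

\textbf{Step 3: Proof of (3).}
By \eqref{eq:harnack}, \eqref{eq:good}, and Duhamel's formula, $\E\int_0^1\kappa(X_s,1-s)\,ds\le C\eta$. Choose $s\le\eta^{1/2}$ with $\E\kappa(X_s,1-s)\le C\eta^{1/2}$, and set $\theta=\eta^{1/4}$. The expected relative entropy of $p_{\theta-s}(X_s,\cdot)$ with respect to $p_\theta(x,\cdot)$ is
\[
\E\,\cE(X_s,\theta-s)-\cE(x,\theta)+n\log\frac\theta{\theta-s}\le\frac{Cs}\theta,
\]
again by \eqref{eq:harnack}. By Pinsker's inequality, there is a point $y$ with $\kappa(y,1-s)\le\frac12$ and $\cK(y,1-s)\le C\cK(x,1)$, such that $p_{\theta-s}(y,\cdot)$ and $p_\theta(x,\cdot)$ are within $C\eta^{1/8}$ in $L^1$.

Let $f$ be the splitting map for $y$ constructed in Step 1, with $|f|\le C(n)$. By Lemma~\ref{lem:taylor}(1) at $y$, the map $\nabla P_{1-\theta}f$ is close to an isometry on a set of nearly full measure for $p_{\theta-s}(y,\cdot)$, and hence for $p_\theta(x,\cdot)$. By the same lemma at $x$, $\nabla P_1f(x)$ is within $\frac12$ of an isometry. A linear change of $f$ completes the proof.
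\end{proof}

\begin{proposition}\label{prop:split}
For small $t$, all points outside a set of $\mu_\vphi$-measure $Ct^{2-6\epsilon}$ belong to $G_t$ and are split at scale $t$.
\end{proposition}

\begin{proof}
Choose $\eta\le\epsilon$ as in Lemma~\ref{lem:split}(3), then $\delta$ as in Lemma~\ref{lem:split}(2), and put $\lambda=(1+2/\delta)/\eta$. Set
\[
\Psi(y)=e^{\lambda y}(y-\eta)_+^2,\qquad Y(t)=\int_M\Psi(\cE)\,d\mu_\vphi,\qquad \Pi=t\p_t\cE+C\fe\ge t|\p\cE|^2 .
\]
Multiplying the equation in \eqref{eq:harnack} by $\Psi(\cE)$ and integrating by parts, we obtain
\[
\frac12\int\Psi\kappa\le\int\Psi\,\Pi+\int\Psi'\,t|\p\cE|^2\le\int(\Psi+\Psi')\,\Pi .
\]
On $G_t\cap\{\cE>\eta\}$, Lemma~\ref{lem:split}(2) gives $2-\eta\le\kappa/2+2\Pi/\delta$. Since $\lambda\Psi\le\Psi'$, it follows that
\[
(2-\eta)Y\le(1+\eta)\int\Psi'\,\Pi+2\int_{M\setminus G_t}\Psi\le(1+\eta)\,tY'+C\int\Psi'\fe+2\int_{M\setminus G_t}\Psi .
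\]
By \eqref{eq:crude}, $e^{\lambda\cE}+\Psi+\Psi'\le Ct^{-\epsilon}$. Thus \eqref{eq:K} and \eqref{eq:Gt} show that $M\setminus G_t$ contributes at most $Ct^{2-5\epsilon}$ to the last two terms. On $G_t$ the function $\fe$ is small, so $C\Psi'\fe\le\eta\Psi+C't^{-\epsilon}\ell^2\cK$. Using \eqref{eq:K} once more, we arrive at
\[
tY'\ge(2-4\eta)Y-Ct^{2-5\epsilon}\ge(2-6\epsilon)Y-Ct^{2-5\epsilon}.
\]
Hence $(t^{6\epsilon-2}Y)'\ge-Ct^{\epsilon-1}$. We integrate from $t$ up to a fixed small time, at which $Y$ is bounded by \eqref{eq:crude}. This gives $Y(t)\le Ct^{2-6\epsilon}$, and so $\mu_\vphi\{\cE>2\eta\}\le Ct^{2-6\epsilon}$. We conclude by Lemma~\ref{lem:split}(3) and \eqref{eq:Gt}.
\end{proof}

\subsection{Construction of holomorphic charts}

From now on, a quantity is \emph{small} if it is $O(t^c)$ for some $c>0$, and \emph{moderate} if it is $O(t^{-C})$ for some $C$. An event is \emph{likely} if its complement has small probability. The exponents may depend on $\epsilon$, but not on $x$, $t$, or the time of the flow.

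\begin{proposition}\label{prop:chart}
For all $t$ close to zero there is $\rho\in[t^{1/2+\epsilon},t^{1/2}]$ with the following property. Let $x\in G_t$ be split at scale $t$. Then there is a map $\Phi$ from $B_3$ to a background coordinate ball, given by holomorphic polynomials of bounded degree, such that $\Phi(0)=x$, $|\det D\Phi|^{-1}$ is moderate, and:
\begin{enumerate}
\item there is a function $\chi$ of small $W^{1,2}(B_3)$ norm such that $\rho^{-2}\Phi^*\om_\vphi-\om_E$ is small almost everywhere on $\{\chi<1\}$;
\item for every Borel set $E\subset M$, the Lebesgue measure of $\Phi^{-1}(E)$ is at most $CP_{\rho^2}1_E(x)$ plus a small quantity.
\end{enumerate}
\end{proposition}

We shall use an elementary fact. A continuous complex local martingale $Y$ on $[0,s]$ is \emph{conformal} if $Y^2$ is also a local martingale. Then $\log_+(|Y|/b)$ is a local submartingale. Stopping at level $b'>2b$ and applying Doob's inequality, we find
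\begin{equation}\label{eq:conformal}
\PP\bigl(\sup|Y|\ge2b\bigr)\le\log_2(b'/b)\,\Bigl(\PP(|Y_s|>b)+\PP\bigl(\sup|Y|\ge b'\bigr)\Bigr).
\end{equation}
Thus a likely bound at the final time extends to the whole path if a moderate bound is already likely there.

\begin{proof}
\textbf{Step 1: A gauge for the line bundle.}
Choose a background coordinate ball $\mathbb B$ of fixed size centred at $x$, with coordinates $z$. Write $\om=dd^c\phi_0$ there and set $\phi=\phi_0+\vphi$. Let $\mathcal O_A$ be the trivial holomorphic line bundle over $\mathbb B$ with metric $e^{-A\phi}$. We may identify it with $L_A$ so that the connections differ by a one-form bounded in $C^1(\mathbb B,\om)$. The integral of this form along the path has drift and quadratic variation at most $C\int\tau\,ds$.

Put $\ve=t^{\epsilon/4}$. By \eqref{eq:good}, $\|\int_0^t\tau\,ds\|_2\le C\ve^2$. Thus the path leaves $\frac12\mathbb B$ before time $t$ with probability $O(\ve^2)$, and the two developments of a bounded section agree up to $O(\ve)$ in $L^2$. We may therefore use Lemma~\ref{lem:taylor}(2) for $\mathcal O_A$, with an additional error $O(\ve)$.

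Fix an integer $d\ge8/\epsilon$, and put $\theta=\ve^{2/(d+1)}$. By Lemma~\ref{lem:split}(1), $x$ is split at each scale $s=\theta^jt$. Suppose that $As\le1$ and that $\mathcal O_A$ has a section $\sigma$ with $|\sigma|\le1$ and $|\E\wh\sigma_s|\ge2^{-n}$. In units where $s=1$, apply Lemma~\ref{lem:taylor}(2) to the splitting map and invert the polynomial $Q_\theta$ near the origin. This gives $\zeta:M\to T_xM$ with $\|\zeta(X_\theta)-W_\theta\|_2\le C\ve$. Next apply the lemma to $\sigma$, and let $\sigma'$ be $u_\theta\,e^{A|\zeta|^2/4}/Q_\theta(\zeta)$, truncated at norm one. Then $\|\wh\sigma'_\theta-e^{iA\mathsf a_\theta}\|_2\le C\ve$.

Let $k$ be the largest integer with $k\le\ve^{-1/2}$ and $kA\theta s\le1$. The development of the section $(\sigma')^k$ of $\mathcal O_{kA}$ is within $C\ve^{1/2}$ of $e^{ikA\mathsf a_{\theta s}}$, whose mean is $\cosh(kA\theta s/2)^{-n}$. Thus our hypothesis holds again, for the pair $(kA,\theta s)$.

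By \eqref{eq:F}, it holds initially for $(A,s)=(1,t)$ and $\sigma=e^{\phi/2}$. Each step multiplies $As$ by at least $\ve^{-1/3}$ or brings it into $[\frac12,1]$. The latter happens within $16/\epsilon$ steps, at a scale $s_*\ge t^{1+\epsilon}$ independent of $x$. For the rest of the proof we use units where $s_*=1$. We have obtained $A\in[\frac12,1]$, a map $\zeta$, and a section $\sigma$ of $\mathcal O_A$ with $|\sigma|\le1$ such that
\[
\|\zeta(X_1)-W_1\|_2+\|\wh\sigma_1-e^{iA\mathsf a_1}\|_2\quad\text{is small}.
\]

\textbf{Step 2: Peak sections.}
Let $y^1,\dots,y^n$ be unitary coordinates on $T_xM$, and let $y^0=1$. The processes
\[
N^j_s=e^{nA(s-1)/2+iA\mathsf a_s-A|W_s|^2/4}\,y^j(W_s)
\]
are bounded martingales. They are stochastic integrals against $dy^k(W)$ alone, since they arise from holomorphic sections of the model. Put $u^j_s=P_{1-s}(\sigma e^{-A|\zeta|^2/4}y^j(\zeta))$, using $L_A$. By the It\^o isometry, $\|\wh u^j_s-N^j_s\|_2$ and $\E\int_0^1|\bar\p u^j_s|^2ds$ are small. Since $\kappa(x,1)$ is small, \eqref{eq:increment}, \eqref{eq:harnack}, and \eqref{eq:F} provide $s\in[\frac12,1]$ at which
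\[
|\p_s\cE(x,s)|+\E\bigl(|\bar\p u_s^j|^2+|\nabla F|^2+\tau\bigr)(X_s)\quad\text{is small for all }j .
\]
Write $p=p_s(x,\cdot)$. By Lemma~\ref{lem:entropy}(2), $\|\wh{\nabla\log p}+W_s/s\|_2$ is small, and it is likely that $\log(p(X_s)/c_0)+|W_s|^2/2s$ is small. The numbers $c_0^{\pm1}$ are moderate by \eqref{eq:crude}. Let $\delta^4$ be a positive power of $t$ bounding all these errors and exceptional probabilities. Define
\[
v^j=\chi_0\,e^{(F-F(x))/2}\min\bigl\{1,(p/\delta c_0)^{1/2}\bigr\}\,u^j_s ,
\]
where $\chi_0\in C_c^\infty(\mathbb B)$ equals one on $\frac12\mathbb B$. With $dV$ the Riemannian volume and $d\nu=e^{F(x)-F}dV$, we have
\[
c_0\int|\bar\p v^j|^2d\nu\le\frac C\delta\,\E\Bigl(|\bar\p u^j_s|^2+|\nabla F|^2+\tau+|u_s^j|^2|\nabla\log p|^2\,1_{\{p<\delta c_0\}}\Bigr)\le C\delta^{1/5}.
\]
For the last term, replace $\wh u^j_s$, $\wh{\nabla\log p}$, and $p/c_0$ by their Gaussian models, at a cost $C\delta^2$. The resulting expectation is at most $C\delta^{6/5}$, because $As\ge\frac14$.

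The measure $\nu$ is comparable to a constant multiple of Lebesgue measure. By H\"ormander's estimate \cite{Hormander} on $\mathbb B$, with weight $A\phi$, there are holomorphic sections $f^j$ such that $c_0\int|f^j-v^j|^2d\nu$ is small. It is likely that $\delta c_0\le p(X_s)\le2c_0$. Together with \eqref{eq:F}, this makes it likely that $\wh f^j_s-N^j_s$ is small.

By the mean value inequality and the H\"older bound for $\phi$, the norms $|f^j|$ are moderate on $\frac34\mathbb B$. Now $e^{nA(s'-s)/2}\wh f^j_{s'}-N^j_{s'}$, stopped when the path leaves $\frac12\mathbb B$, is a conformal martingale in $s'$. By \eqref{eq:conformal}, it is likely to be small throughout $[0,s]$.

\textbf{Step 3: Holomorphic coordinates along the path.}
Let $h=(f^1/f^0,\dots,f^n/f^0)$, translated so that $h(x)=0$. By Step 2, it is likely that on $[0,\frac12]$ the difference $h(X_s)-y(W_s)$ is small and $|f^0|^{-1}(X_s)$ is moderate. By \eqref{eq:good} and \eqref{eq:F}, it is also likely that $\tau(X_s)$ and $e^{|F|}(X_s)$ stay moderate. We stop the path when one of these bounds fails. Until then, the eigenvalues of $g$ and $g^{-1}$ in the coordinates $z$ are moderate. By Cauchy's estimates, so is each $z$-derivative of $h$.

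The quadratic variation of $h(X)-y(W)$ is likely to be small. Hence there is a fixed time in $[\frac14,\frac12]$ at which $\wh{\p h}-dy$ is likely to be small. The drift of $\wh{\p h}$ is $\frac12\wh\Ric(\wh{\p h})$. If $S$ solves $\dot S=-\frac12S\,\wh\Ric$ with $S_0=I$, then $S\wh{\p h}-dy$ is a conformal local martingale, and $S-I$ is likely to be small. By \eqref{eq:conformal}, it is likely that $\wh{\p h}-dy$ is small throughout $[0,\frac14]$. We add this to the stopping conditions.

Let $\Lambda=t^{-\lambda}$, where $0<\lambda\le\epsilon/8$ is chosen so that all errors and exceptional probabilities so far are at most $\Lambda^{-2}$.

\textbf{Step 4: A polynomial inverse.}
Let $D^kz$ denote the $k$th derivative of $z$ with respect to $h$. It is holomorphic and moderate along the stopped path. Thus $D^kz(X_s)$ is a conformal martingale, with differential $D^{k+1}z\,dh$. We claim that
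\[
|D^kz(X_s)|\le C\Lambda^{2k}\quad\text{on }[0,2^{-k-2}],\quad\text{with probability at least }1-C\ell^k\Lambda^{-2},
\]
where $C$ depends on $k$. This is clear for $k=0$. Given the claim for $k$, the It\^o isometry provides a fixed time in $[2^{-k-3},2^{-k-2}]$ at which $|D^{k+1}z|\le C\Lambda^{2k+2}$, with the same type of probability. Then \eqref{eq:conformal} proves the claim for $k+1$.

Let $\Phi_0$ be the Taylor polynomial of degree $m$ of $z$, as a function of $h$, at $x$. The remainders $R_k=D^kz(X)-D^k\Phi_0(h(X))$ vanish initially for $k\le m$, and satisfy $dR_k=R_{k+1}dh$. On $[0,\Lambda^{-8}]$, each integration gains a factor $\Lambda^{-3}$, outside an event of probability $C\Lambda^{-2}$. Since $|R_{m+1}|\le C\Lambda^{2m+2}$, it is likely that
\[
|R_0|+|R_1|\le C\Lambda^{2-m}\quad\text{on }[0,\Lambda^{-8}].
\]
The matrix $(Dz)^{-1}$ is moderate with an exponent independent of $m$, and $|D^2\Phi_0|\le C\Lambda^4$ on $B_{\Lambda^{-2}}$. Fix $m$ large. By the inverse function theorem, it is likely that $X$ lifts through $\Phi_0$ on $[0,\Lambda^{-8}]$ to a continuous path from the origin, close to $h(X)$, along which $\Phi_0^*\om_\vphi-\om_E$ is small.

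\textbf{Step 5: Capacity.}
Set $\Phi(y)=\Phi_0(\Lambda^{-4}y)$ and $\rho^2=\Lambda^{-8}s_*$, and return to the original units. For suitable $c>0$, let $U\subset B_\Lambda$ be the open set where $|\rho^{-2}\Phi^*\om_\vphi-\om_E|<t^c$. Extend $\rho^{-2}\Phi^*g$ from $U$ to a smooth Riemannian metric on $\mathbb C^n$, uniformly close to the Euclidean one. By Step 4, Brownian motion of this metric, started at the origin, is likely to stay in $U$ up to time one.

By Aronson's estimates \cite{Aronson}, its Dirichlet heat kernel on $B_4$, with pole at the origin, is bounded below on $\overline{B_3}\times[\frac12,1]$. This proves (2). By the last exit formula, it also shows that $\overline{B_3}\setminus U$ has small capacity in $B_4$. Its equilibrium potential is the function $\chi$ in (1).

Finally, (1), (2), and \eqref{eq:F} show that $|\det D\Phi|^2/c_1-1$ is small on most of $B_3$, for a constant $c_1$ comparable to $\rho^{2n}e^{-F(x)}$. This function is a real polynomial of bounded degree, so it is small on all of $B_3$. Thus $|\det D\Phi|^{-1}$ is moderate.
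\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

It remains to check that the flow is $\ve$-flat in the charts just constructed. We keep the parameter $t$ and the terminology of the last subsection, and denote the time of the flow by $t_0\in[T/2,T)$.

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
\textbf{Step 1: The exceptional set.}
Let $\rho$ be given by Proposition~\ref{prop:chart}. Apply Lemma~\ref{lem:time} at time $t_0$, with $h=\rho^4$ and $b=\rho^{2+\epsilon}$. The resulting set $E$ has measure at most $C\rho^{4-2\epsilon}$, so $\mu_{t_0}\{P_{\rho^2}1_E>\rho^\epsilon\}\le C\rho^{4-3\epsilon}$. By Proposition~\ref{prop:split}, every $x$ outside a set of measure $Ct^{2-6\epsilon}$ therefore has a chart $\Phi$ for which $E'=\Phi^{-1}(E)$ has small measure. For such a chart, put
\[
\phi(z,s)=\rho^{-2}\bigl(\phi_0+\vphi(t_0+\rho^4s)\bigr)(\Phi(z))+\rho^2\underline Rs,\qquad -1\le s\le0 .
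\]
This solves $\p_s\phi=R$. The map $\Phi$ has bounded derivatives, moderate inverse Jacobian, and bounded multiplicity by B\'ezout's theorem. Proposition~\ref{prop:potential} thus shows that $\cM(\phi)$ is moderate, with an exponent independent of $p$. Below we shrink $B_3$ finitely many times, always keeping $B_1$.

\textbf{Step 2: The final time slice.}
Let $w=\phi(\cdot,0)-|z|^2$ and $K=\sup|w|$. We apply Lemma~\ref{lem:psh}(2), with the upper sign and $k=0$, to $\chi$ times a cutoff function. With Proposition~\ref{prop:chart}(1), this gives
\[
\|dd^cw\|_{L^1}\le Ct^c(1+K)
\]
on a smaller ball. By the $dd^c$-lemma and the closed graph theorem, we may subtract a pluriharmonic function from $\phi$ so that $\|w\|_{L^1}$ satisfies the same bound on a still smaller ball. This function is moderate in $C^1$. Lemma~\ref{lem:psh}(1) then gives $\sup|w|\le Ct^{c'}(1+K)$, with $c'>0$ depending only on $c$ and $n$. Since $K$ is moderate at the start, finitely many repetitions make $\sup|w|$ small.

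\textbf{Step 3: Earlier times.}
For continuous plurisubharmonic $u,v$ with $|v-|z|^2|\le\delta\le1$, and a test function $\zeta$, integration by parts and the Chern--Levine--Nirenberg inequalities give
\begin{equation}\label{eq:CLN}
\Bigl|\int\zeta u\,\bigl((dd^cv)^n-dz\bigr)\Bigr|\le C(\zeta)\,\delta\sup|u| .
\end{equation}
First take $u=1$ and $v=\phi(\cdot,0)$. The density of $(dd^cv)^n$ differs from one by a small quantity outside a set of small measure. Hence $E'$ also has small measure for $(dd^c\phi(\cdot,0))^n$, on a smaller ball.

Now fix $s\in[-1,0]$. Let $v$ be the function of Lemma~\ref{lem:time} for $t'=t_0+\rho^4s$, transported to the chart in the same way as $\vphi(t_0)$. Then $v\le\phi(\cdot,0)$, and $v\ge\phi(\cdot,0)-2\rho^\epsilon$ outside $E'$. Such plurisubharmonic functions are bounded in $L^2_{\rm loc}$, so $v-|z|^2$ is small in $L^1_{\rm loc}$. The $C^a$ norm of $v$ is moderate, by Lemma~\ref{lem:time}, Proposition~\ref{prop:potential}, and \cite{Kolodziej}. Thus Lemma~\ref{lem:psh}(1) applies. Together with Lemma~\ref{lem:time}, it gives a positive power $\delta$ of $t$ such that
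\[
|v-|z|^2|\le\delta,\qquad \phi(\cdot,s)\ge|z|^2-\delta,\qquad \int_{\{U>0\}}(dd^cv)^n\le\delta,
\]
where $U=(\phi(\cdot,s)-|z|^2-\delta)_+$. The function $U+|z|^2$ is plurisubharmonic. Applying \eqref{eq:CLN} to it and to $|z|^2$, we find $\int\zeta U\,dz\le C\delta(1+\sup U)$. By the mean value inequality, $U\le C\delta^{1/(n+1)}(1+\sup U)$ on a smaller ball. Finitely many repetitions make $\sup U$ small.

\textbf{Step 4: Conclusion.}
We have shown that $\phi-|z|^2$ is small on $B_1\times[-1,0]$, while $\cM(\phi)$ is moderate. We choose $N$ in terms of the two exponents, and then $p$ by Proposition~\ref{prop:local}. For all $t$ close to zero, that proposition applies with $\ve$ a positive power of $t$. By lifting paths, we see that $\Phi(B_{1/4})$ contains $B_{g(t_0)}(x,\rho/8)$. Hence $\mathbf r(x,t_0)\ge\rho/8$, and
\[
\mu_{t_0}\bigl\{\mathbf r(\cdot,t_0)<t^{1/2+\epsilon}/8\bigr\}\le Ct^{2-6\epsilon}.
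\]
The constants do not depend on $t_0$. Since $(2-6\epsilon)/(\frac12+\epsilon)\to4$ as $\epsilon\to0$, the theorem follows.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:main}}

\begin{proof}
\textbf{Step 1: Convergence on $M$.}
By \eqref{eq:basic}, $\vphi(t)$ converges for $d_2$, and hence in $L^1(\mu_0)$ \cite{Darvas1}. Proposition~\ref{prop:potential} makes the convergence uniform and the limit H\"older continuous. In particular, $\mu_t\to\mu_{\vphi_T}$ weakly.

Fix $\delta>0$ and a sequence $t_i\to T$. In the preceding proof, the maps $\Phi$ have local inverses with uniform bounds once the scale is fixed. Thus there are $r>0$ and compact sets $K_i$, with $\mu_{t_i}(K_i)\ge1-\delta$, having the following property. On the background $r$-neighbourhood of $K_i$, during the times $[t_i-r^4,t_i]$, the forms $\om_\vphi$ are uniformly positive and bounded in every $C^k$ norm. A Hausdorff limit $K$ of the $K_i$ has $\mu_{\vphi_T}(K)\ge1-\delta$, and the flow is smooth up to time $T$ near $K$. We let $\Omega$ be the union of these neighbourhoods as $\delta\to0$.

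\textbf{Step 2: The metric limit.}
By Lemma~\ref{lem:heat}, the number of disjoint balls of any given radius in $(M,g(t))$ is uniformly bounded. Gromov's theorem gives a subsequential limit $Z$. The functions $\mathbf r(\cdot,t_i)$ are $1$-Lipschitz, so we may assume that they converge to a function on $Z$. Let $\Sigma$ be its zero set. On the complement, all derivatives of the curvature are locally bounded and the volume does not collapse. The convergence there is therefore smooth, and the limit is K\"ahler.

Finally, consider $k$ points of $\Sigma$ at mutual distances at least $3r$. For large $i$, they give $k$ disjoint $r$-balls contained in $\{\mathbf r(\cdot,t_i)<2r\}$. Lemma~\ref{lem:heat} and Theorem~\ref{thm:main} imply $k\le Cr^{q-2n-2\epsilon}$ for all $q<4$ and $\epsilon>0$. Hence $\Sigma$ has upper Minkowski dimension at most $2n-4$.
\end{proof}

\end{document}
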